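\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}
\newtheorem{lemma}[theor]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\title{Discontinuous phase transitions for lattice models \\ with sexual reproduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mean-field models with sexual reproduction predict that, as the birth rate decreases, the population collapses from a positive density directly to extinction.
We prove this prediction for stochastic models on the square lattice with nearest neighbor interactions and no small parameter.
The main example is Toom's north-east-center model with deaths, in which a site can be occupied only if two of its three parent sites were occupied in the previous generation.
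We show that the upper invariant measure of this process is nontrivial at the critical value, so that the equilibrium density has a jump.
The same holds for a two-parameter family of rules in every dimension $d \geq 2$, for a static environment, which includes directed triangular bootstrap percolation, and for Toom's model in continuous time.
The proofs use superadditivity and positive correlations to show that extinction is an open condition.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A population whose growth rate is negative at low density is said to experience a strong Allee effect, and the need to find a mate is one of the usual causes.
In deterministic models, this effect makes extinction abrupt.
For instance, the largest equilibrium of the equation $u' = \lambda u^2 (1 - u) - u$, which describes one patch in Lanchier's model with sexual reproduction \cite{L}, drops from $1/2$ to zero when $\lambda$ falls below four.
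A basic question is whether such a jump persists when individuals are discrete and only interact with their neighbors.
It need not: in one dimension, the process in which two adjacent individuals are required for a birth dies out at its critical value \cite{D26b}, as does the basic contact process \cite{BG}.

Most rigorous results about spatial models with sexual reproduction compare the process with its mean-field limit, using fast stirring \cite{DN, No}, long range dispersal \cite{Ne}, or large patches \cite{FL, L}.
These comparisons locate the transition up to a small window of parameters, but do not describe the density inside this window.
Discontinuous transitions have been established on trees and random regular graphs \cite{CD, FS}, and a recent preprint \cite{D26a} asserts one for one-dimensional models with sufficiently fast stirring.
In two dimensions, the classical models in which a birth requires two parents are those of Toom \cite{T} and of Durrett and Gray \cite{D86}.
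Simulations of Toom's model point to a first order transition \cite{BeGr, SST} but, to our knowledge, this has not been proved.
In the related setting of bootstrap percolation, Toninelli and Biroli \cite{TB} proved discontinuity for the spiral model, which is designed to have the same critical value as oriented percolation.

In this paper, we prove that the transition of Toom's model with deaths is discontinuous.
The proof uses neither a mean-field limit nor any knowledge of the critical value, and its idea is the following.
A large vacant region looks like a triangle, and the process dies out if the three sides can be pushed outward at a linear rate, a property that is stable under small changes of the parameters.
Now, a site that owes its vacancy to a death at distance $L$ is the endpoint of a vacant path, and this path carries one of the sides outward by a distance of order $L$.
If no side can be pushed outward at a linear rate, then superadditivity forces the probabilities of these events to be summable over dyadic scales.
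With positive probability none of them occurs, and the process survives.

The linear forms that measure the positions of the sides go back to Toom \cite{T}, see also \cite{SST}, and a directional description of critical values in bootstrap percolation was developed by Hartarsky \cite{H21}.
Our Lemma \ref{lem:summable} is a variant of an argument of Hammersley and Kesten for superconvolutive sequences \cite{Ha}.
The use of contributions from all scales to produce a jump is reminiscent of the work of Aizenman and Newman \cite{AN} on long range percolation.

\section{Model description and main results}
\label{sec:results}

Let $d \geq 2$ and $n := d + 1$, and fix affinely independent vectors $w_1, \ldots, w_n \in \Z^d$.
The sites $x + w_i$ are called the parents of $x$.
The state in generation $t$ is a configuration
$$ \eta_t : \Z^d \longrightarrow \{0, 1 \} \quad \hbox{where} \quad 0 = \hbox{vacant} \quad \hbox{and} \quad 1 = \hbox{occupied}. $$
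The model has two parameters $0 \leq a \leq b \leq 1$.
A site is occupied with probability $b$ if all its parents were occupied in the previous generation, with probability $a$ if exactly one of them was vacant, and with probability zero otherwise.
When $d = 2$, there are three parent sites and a birth requires an occupied pair.
To construct the process, we give each space-time point an independent mark $\omega (x, t)$ equal to $0, 1, 2$ with respective probabilities $1 - b$, $b - a$, $a$, and set
\begin{equation}
\label{eq:rule}
 \eta_t (x) = 0 \quad \hbox{if and only if} \quad \# \{i : \eta_{t - 1} (x + w_i) = 0 \} \ \geq \ \omega (x, t).
\end{equation}
The process is attractive, so the density of its upper invariant measure is the decreasing limit
\begin{equation}
\label{eq:theta}
 \theta \ := \ \lim_{t \to \infty} P \,(\eta_t (0) = 1 \ | \ \eta_0 \equiv 1).
\end{equation}
We say that the process survives when $\theta > 0$ and dies out when $\theta = 0$.

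Toom's model with deaths is the case where $d = 2$, the parents of a site are the site itself and its north and east neighbors, and $a = b = p$.
Its mean-field approximation $u \mapsto p \,(3u^2 - 2u^3)$ has a positive fixed point exactly when $p \geq 8/9$.
In particular, the survival region is closed.
Our first theorem shows that this remains true for the spatial model.

\begin{theor}
\label{th:discrete}
 For all $d \geq 2$, the set $\{(a, b) : \theta (a, b) > 0 \}$ is closed.
\end{theor}

Let $p \mapsto (a (p), b (p))$ be any continuous nondecreasing curve from $(0, 0)$ to $(1, 1)$, and let $p_c$ be the infimum of the values of $p$ for which the process survives.
The theorem gives
\begin{equation}
\label{eq:jump}
 \theta (p) = 0 \ \ \hbox{for all} \ p < p_c \qquad \hbox{and} \qquad \theta (p) \geq \theta (p_c) > 0 \ \ \hbox{for all} \ p \geq p_c.
\end{equation}
This applies to Toom's model with deaths, for which $p_c < 1$ by \cite{T} and $p_c \approx 0.947$ according to simulations \cite{SST}.
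It also applies to $a = p$ and $b = 1 - (1 - p)^3$, where each occupied pair of parents gives birth independently with probability $p$.
The theorem fails for $d = 1$, where the case $a = b$ is oriented site percolation.

Next, we look at a static environment, in which $\omega (x, t) = \omega (x)$ is drawn once for each site and used in all generations.
When $a = b = p$, this means that a fraction $1 - p$ of the habitat is permanently destroyed.
The density $\theta$ is again defined by \eqref{eq:rule}--\eqref{eq:theta}.

\begin{theor}
\label{th:static}
 Let $d \geq 2$ and $w_1 + \cdots + w_n = 0$.
 Then, for the process in a static environment, the set $\{(a, b) : \theta (a, b) > 0 \}$ is closed.
\end{theor}

For $a = b$ and the three vectors $(1, 0)$, $(0, 1)$, $(-1, -1)$, the vacant sites evolve according to directed triangular bootstrap percolation, the benchmark subcritical model introduced in \cite{BBPS}.
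The theorem shows that a positive fraction of the sites is never infected at the critical density of this model.

Finally, we consider a continuous-time process on $\Z^2$.
Let $\lambda > 0$ and $\kappa \geq 0$, and call $x - e_1$ and $x - e_2$ the parents of $x$.
The transitions at site $x$ are
$$ \begin{array}{rcll}
    0 & \to & 1 & \hbox{at rate} \ \ \lambda \ \eta (x - e_1) \,\eta (x - e_2), \vspace*{3pt} \\
    1 & \to & 0 & \hbox{at rate} \ \ 1 + \kappa \,(1 - \eta (x - e_1))(1 - \eta (x - e_2)). \end{array} $$
This is the process with sexual reproduction of Durrett and Gray \cite{D86}, with an additional death rate $\kappa$ for individuals whose two parent sites are vacant.
Up to a reflection, the case $\kappa = \lambda$ is Toom's model in continuous time: each site applies the majority rule at rate $\lambda$ and individuals die at rate one.

\begin{theor}
\label{th:continuous}
 The set $\{(\lambda, \kappa) : \theta (\lambda, \kappa) > 0 \}$ is relatively closed in the region $\lambda < 1 + \kappa$.
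\end{theor}

The line $\kappa = \lambda$ lies in this region, and the critical value on this line is finite by \cite{G}, so \eqref{eq:jump} also holds for Toom's model in continuous time.
The assumption $\lambda < 1 + \kappa$ is used to fill the space between two diverging vacant paths.
Our results do not cover the transition of the process with $\kappa = 0$ or that of the patch model with symmetric dispersal \cite{L}, and they give no estimate for the size of the jump.

\section{Common part of the proofs}
\label{sec:slabs}

In each model, we fix parameters for which $\theta = 0$ and prove that $\theta = 0$ for all nearby parameters.
This section shows that extinction allows one side of a vacant region to move outward, and the next two sections deduce extinction for nearby parameters.
Throughout, $c$ and $C$ denote positive constants that may change from line to line, $|\cdot|$ is the supremum norm, and an estimate is said to hold \emph{uniformly} if it holds with the same constants in a neighborhood of the fixed parameters.

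Each model will be described by marks $\omega_x$ indexed by $x \in \Z^n$ for some $n \geq 3$. Let
$$ \psi (x) \ := \ x_1 - x_2 \qquad \hbox{and} \qquad S_I \ := \ \{x \in \Z^n : \psi (x) \in I \} \quad \hbox{for every interval} \ I. $$
We call $S_I$ a slab and $S_{\{k \}}$ a layer.
An event is \emph{local} if it depends on finitely many marks, and \emph{increasing} if it is preserved when the marks are changed in favor of vacancy.
The following properties will be immediate in all three models.
\begin{itemize}
 \item The law of the marks is invariant under translations and under the exchange of the first two coordinates, and different layers are independent.
  Increasing events are positively correlated (Harris' inequality).
  The probability of a local event is continuous in the parameters.
 \item Each $\Lambda \subset \Z^n$ generates a vacant set $B (\Lambda)$, which only depends on the marks in $\Lambda$.
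  This set is nondecreasing in $\Lambda$ and in the marks, is covariant under the symmetries above, and is the union of the sets $B (\Lambda')$ over all finite $\Lambda' \subset \Lambda$.
  Moreover, $\theta = P \,(0 \notin B (\Z^n))$.
\end{itemize}
A \emph{connection rule} is a family of increasing events $\{y \to x \ \hbox{in} \ \Lambda \}$, depending only on the marks in $\Lambda$, that is transitive and translation covariant, and such that $y \to x$ in $\Lambda$ if and only if $y \to x$ in some finite subset of $\Lambda$.
We omit $\Lambda$ when $\Lambda = \Z^n$, and write
$$ y \Rightarrow x \qquad \hbox{when} \qquad y \to x \ \ \hbox{in} \ \ S_{(\psi (y), \,\psi (x)]}. $$
A vector $u \in \R^n$ is \emph{attainable} if there is $\delta > 0$ such that, uniformly,
$$ P \,(0 \to z) \ \geq \ 1 - C e^{- cN} \quad \hbox{for all} \ N > 0 \ \hbox{and} \ z \in \Z^n \ \hbox{with} \ |z - Nu| \leq \delta N. $$
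By transitivity, the attainable vectors form an open convex cone.

A \emph{crossing of width} $W \in \{1, 2, \ldots \}$ is a random vector $Z \in \Z^n$, determined by the marks in $S_{(-W, 0]}$, such that
$$ \psi (Z) = W, \qquad -Z \Rightarrow 0, \qquad P \,(|Z| > r) \leq C e^{- cr} \ \hbox{uniformly}, $$
and such that each event $\{Z = z \}$ is a countable union of local events.
The probabilities $P \,(Z = z)$ are then lower semicontinuous in the parameters and sum to one, so they are continuous, and so is $EZ$.
Two crossings can be concatenated by applying the second one to the marks seen from the point $-Z$ given by the first one.
This produces a crossing whose width is the sum of the two widths and which, by independence of the layers, is a sum of independent copies of the two vectors.

We now assume that we are given finitely many connection rules $\to_j$ and linear forms $\nu_j$ on $\R^n$.
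One should think of $\to_j$ as describing how side $j$ of a vacant region can move, and of $\nu_j$ as measuring its outward progress.
Our assumptions are the following.
\begin{enumerate}
 \item[(H1)] Each rule has a crossing of width one.
 \item[(H2)] For each rule, there is a nonempty open cone $\mathcal C$ such that, uniformly,
  $$ P \,(-z \to 0 \ \hbox{in} \ \{x : |x| \leq |z| \}) \ \geq \ 1 - C e^{- c |z|} \quad \hbox{for all} \ z \in \mathcal C \cap \Z^n. $$
 \item[(H3)] There is $c_0 > 0$ such that $\max_j \nu_j (z) \geq 2 c_0 \,\psi (z)$ whenever $\psi (z) \geq 0$.
 \item[(H4)] There are $f_j \in \Z^n$ with $\psi (f_j) = 1$ such that, almost surely, if $\Lambda$ is a minimal finite set with $0 \in B (\Lambda)$, then $y - f_j \to_j 0$ in $\Lambda$ for all $y \in \Lambda$ and all $j$.
 \item[(H5)] There is $j$ with $\nu_j (e_3) > 0$ such that, for every slab $S$, if $0 \in B (S)$ almost surely then $- e_3 \to_j 0$ in $S$ almost surely.
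\end{enumerate}
The objective is to prove that, if $\theta = 0$, then some rule $\to_j$ has an attainable vector $u$ with $\nu_j (u) > 0$.
We argue by contraposition in three steps. \medskip

\noindent {\bf Step 1} -- If there is no such vector, the best progress across a slab has a nonpositive mean, and the probabilities of its upper deviations are summable over dyadic widths. \medskip

\noindent {\bf Step 2} -- A connection with linear progress that ends at a given point can be completed into an upper deviation, so the probabilities of such connections are also summable. \medskip

\noindent {\bf Step 3} -- A site which is vacant, but not because of the marks in a fixed slab, is the endpoint of such a connection. This implies that $\theta > 0$. \medskip

In Lemmas \ref{lem:point}--\ref{lem:rides}, we fix one rule and drop the index $j$.

\begin{lemma}
\label{lem:point}
 Let $Z$ be a crossing of width $W$ with mean $\bar Z$ at the fixed parameters, and let $u \in \mathcal C$ with $0 < |u| \leq W/30$.
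 There is $\delta > 0$ such that, uniformly,
 $$ P \,\big(-z \to 0 \ \hbox{in} \ S_{(- NW - 5N |u|, \,0]} \big) \ \geq \ 1 - C e^{- cN} $$
 for all integers $N \geq 1$ and all $z \in \Z^n$ with $|z - N (\bar Z + u)| \leq \delta N$.
 In particular, $\bar Z + u$ is attainable.
\end{lemma}

\begin{proof}
 Choose $\delta \leq |u| / 6$ such that the closed ball with center $u$ and radius $3 \delta$ is contained in $\mathcal C$, and let $Y$ be the concatenation of $N$ copies of $Z$.
 For nearby parameters we have $|EZ - \bar Z| \leq \delta$, so Chernoff's bound gives $|Y - N \bar Z| \leq 2 \delta N$ outside an event of exponentially small probability.
 For each of the $O (N^n)$ values $y$ of $Y$ that satisfy this inequality,
 $$ z - y \in \mathcal C \qquad \hbox{and} \qquad N |u| / 2 \ \leq \ |z - y| \ \leq \ 2N |u|. $$
 By (H2) and a union bound, outside an event of exponentially small probability, each such $y$ satisfies $-z \to -y$ in the ball with center $-y$ and radius $2N |u|$.
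 On this ball, $|\psi + NW| \leq 4N |u|$, so the ball is contained in the slab of the statement.
 Since $-Y \Rightarrow 0$, the result follows from transitivity.
\end{proof}

In the next three lemmas, we assume that
\begin{equation}
\label{eq:no-gain}
 \nu (u) \leq 0 \quad \hbox{for every attainable vector} \ u,
\end{equation}
and study the best progress across a slab of width $W$, defined as
$$ X_W \ := \ \sup \,\{\nu (z) : \psi (z) = W \ \hbox{and} \ -z \Rightarrow 0 \}. $$

\begin{lemma}
\label{lem:limit}
 Assume \eqref{eq:no-gain}.
 Then $X_W$ is integrable, $E X_W \leq 0$, and $X_{W + W'}$ stochastically dominates the sum of independent copies of $X_W$ and $X_{W'}$.
 There is $\gamma \leq 0$ such that $X_W / W \to \gamma$ in $L^1$.
 For all $\ep > 0$, there is a crossing $Z$ of some width $W$ such that $\nu (EZ) \geq (\gamma - \ep) W$.
\end{lemma}

\begin{proof}
 Let $Z^0$ be the concatenation of $W$ crossings of width one.
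 For $R \geq 1$, let $Z^R$ maximize $\nu$, with ties broken in a fixed order, among $Z^0$ and the vectors $z$ such that
 $$ |z| \leq R, \qquad \psi (z) = W, \qquad -z \to 0 \ \ \hbox{in} \ \ S_{(-W, 0]} \cap \{x : |x| \leq R \}. $$
 Then $Z^R$ is a crossing, and $\nu (Z^0) \leq \nu (Z^R) \uparrow X_W$ as $R \to \infty$.
 Lemma \ref{lem:point} with $u \to 0$ and \eqref{eq:no-gain} give $E \nu (Z^R) \leq 0$.
 By monotone convergence, $X_W$ is integrable and $E X_W \leq 0$.
 Concatenating these crossings for the widths $W$ and $W'$ and letting $R \to \infty$ gives the stochastic domination.
 In particular, by Fekete's lemma,
 $$ \gamma \ := \ \lim_{W \to \infty} E X_W / W \ = \ \sup_W E X_W / W \ \in \ [E X_1, 0]. $$
 For fixed $W_0$, the variable $X_W$ dominates an independent sum of $\lfloor W / W_0 \rfloor$ copies of $X_{W_0}$ and fewer than $W_0$ copies of $X_1$.
 By the law of large numbers in $L^1$,
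 $$ \limsup_{W \to \infty} \,E \,(X_W / W - \gamma)^- \ \leq \ \gamma - E X_{W_0} / W_0. $$
 The right-hand side can be made arbitrarily small and the means converge to $\gamma$, which gives convergence in $L^1$.
 For the last assertion, take $Z = Z^R$ with $W$ and then $R$ large.
\end{proof}

\begin{lemma}
\label{lem:summable}
 Assume \eqref{eq:no-gain}.
 Then $\sum_k P \,(X_{2^k} \geq (\gamma + \ep) \,2^k) < \infty$ for all $\ep > 0$.
\end{lemma}

\begin{proof}
 Let $U_k := 2^{-k} X_{2^k}$, let $U_k'$ be an independent copy, and set $F (x) := \min (x, \gamma + 2 \ep / 3)$.
 By concavity, the difference
 $$ F \Big(\frac{x + x'}{2} \Big) - \frac{F (x) + F (x')}{2} $$
 is nonnegative, and it is at least $\ep / 6$ when $x \geq \gamma + \ep$ and $x' \leq \gamma + \ep / 3$.
 Since $F$ is nondecreasing and $U_{k + 1}$ dominates $(U_k + U_k') / 2$, we get
 $$ E F (U_{k + 1}) - E F (U_k) \ \geq \ (\ep / 6) \ P \,(U_k \geq \gamma + \ep) \ P \,(U_k \leq \gamma + \ep / 3). $$
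 The left-hand side is summable because $F$ is bounded from above, and the last factor tends to one by Lemma \ref{lem:limit}.
\end{proof}

This completes the first step.
For the second step, let $D_L$ be the increasing event that there exists $y \in \Z^n$ such that
$$ L < - \psi (y) \leq 2L, \qquad \nu (-y) \geq c_0 L, \qquad y \to 0 \ \ \hbox{in} \ \ S_{(\psi (y), \,2L]}. $$

\begin{lemma}
\label{lem:rides}
 Assume \eqref{eq:no-gain}.
 Then $\sum_k P \,(D_{2^k}) < \infty$.
\end{lemma}

\begin{proof}
 Let $\ep := c_0 / 24$.
 By Lemma \ref{lem:summable}, it suffices to prove that
\begin{equation}
\label{eq:rides}
 P \,(X_{8L} \geq (\gamma + \ep) \,8L) \ \geq \ P \,(D_L) / 4 \quad \hbox{for all $L$ large}.
\end{equation}
 We extend the connection in $D_L$ at both ends, using positive correlations at its deterministic endpoint and independence of the layers at its random starting point.

 By Lemma \ref{lem:limit}, there is a crossing of some width $W$ whose mean satisfies $\nu (\bar Z) \geq (\gamma - \ep) W$.
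 Choose $u$ as in Lemma \ref{lem:point} and so small that $\nu (\bar Z + u) > (\gamma - 2 \ep) \,\psi (\bar Z + u)$.
 Let $N := \lfloor 3L / W \rfloor$ and let $z$ be a lattice point closest to $N (\bar Z + u)$.
 Since $N |u| \leq L / 10$, for all $L$ large,
 $$ 2L \leq \psi (z) \leq 4L, \qquad NW + 5N |u| \leq \psi (z) + L, \qquad \nu (z) \geq (\gamma - 2 \ep) \,\psi (z). $$
 By Lemma \ref{lem:point}, the increasing event $A := \{-z \to 0 \ \hbox{in} \ S_{(- \psi (z) - L, \,0]} \}$ has probability at least $1/2$ for all $L$ large.
 Say that $y$ is good if $A$ occurs and
 $$ L < \psi (- z - y) \leq 2L, \qquad \nu (- z - y) \geq c_0 L, \qquad y \to -z \ \ \hbox{in} \ \ S_{(\psi (y), \,2L - \psi (z)]}. $$
 By Harris' inequality and translation invariance, there is a good site with probability at least $P \,(D_L) / 2$.
 A good site satisfies $y \Rightarrow 0$, and the event that $y$ is good only depends on the marks in $S_{(\psi (y), 0]}$.

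 When there is a good site, let $Y$ be a good site with the largest value of $\psi$, with ties broken by a fixed enumeration of $\Z^n$.
 The event $\{Y = y \}$ also only depends on the marks in $S_{(\psi (y), 0]}$.
 Let $W' := 8L + \psi (y) \geq 2L$.
 Given $Y = y$, the best progress across the slab $S_{(- 8L, \,\psi (y)]}$ with endpoint $y$ therefore has the law of $X_{W'}$.
 By Lemma \ref{lem:limit}, for all $L$ large, it is at least $(\gamma - 2 \ep) W'$ with probability at least $1/2$.
 On this event, since $\gamma \leq 0$ and $\psi (z) + W' \leq 8L$,
 $$ X_{8L} \ \geq \ (\gamma - 2 \ep)(\psi (z) + W') + c_0 L \ \geq \ (\gamma - 2 \ep) \,8L + 24 \,\ep L \ = \ (\gamma + \ep) \,8L. $$
 This proves \eqref{eq:rides}.
\end{proof}

We can now complete the third step.

\begin{lemma}
\label{lem:key}
 Assume {\rm (H1)--(H5)} and $\theta = 0$.
 Then there exist $j$ and a vector $u$, attainable for the rule $\to_j$, such that $\nu_j (u) > 0$.
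\end{lemma}

\begin{proof}
 We assume that \eqref{eq:no-gain} holds for all the rules and prove that $\theta > 0$.
 First, we claim that
\begin{equation}
\label{eq:slab-positive}
 P \,(0 \notin B (S_{[-R, R]})) \ > \ 0 \quad \hbox{for all integers} \ R \geq 1.
\end{equation}
 Otherwise, for the rule in (H5), almost surely $y - e_3 \to_j y$ in $S_{[-2R, 0]}$ for all $y$ with $\psi (y) = -R$.
 Moving backward from the origin, use a crossing $Z$ of width $R$, then $r$ such connections, and then a crossing $Z'$ of width $R + 1$.
 This gives
 $$ E X_{2R + 1} \ \geq \ \nu_j (EZ) + r \,\nu_j (e_3) + \nu_j (EZ') \quad \hbox{for all} \ r \geq 1, $$
 which contradicts Lemma \ref{lem:limit}.

 Let $D_L^j$ be the event $D_L$ for rule $j$, and let $\hat D_L^j$ be its image under the exchange of the first two coordinates.
 By Lemma \ref{lem:rides}, for $k_0$ large, the increasing event
 $$ D \ := \ \bigcup_j \ \bigcup_{k \geq k_0} \big(D_{2^k}^j \cup \hat D_{2^k}^j \big) $$
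 has probability at most $1/2$.
 We also take $k_0$ so large that $R := 2^{k_0}$ satisfies $c_0 R \geq \max_j |\nu_j (f_j)|$.

 Assume that $0 \in B (\Z^n)$ but $0 \notin B (S_{[-R, R]})$, and let $\Lambda$ be a minimal finite set with $0 \in B (\Lambda)$.
 Then $r := \max_{\Lambda} |\psi| > R$, so $L \leq r < 2L$ for some $L = 2^k$ with $k \geq k_0$.
 Suppose that there is $y \in \Lambda$ with $\psi (y) = -r$.
 By (H3), there is $j$ such that $\nu_j (-y) \geq 2 c_0 r$, and by (H4), the point $y' := y - f_j$ satisfies
 $$ - \psi (y') = r + 1 \in (L, 2L], \qquad \nu_j (-y') \geq c_0 L, \qquad y' \to_j 0 \ \ \hbox{in} \ \ \Lambda \subset S_{(\psi (y'), \,2L]}. $$
 Hence, $D_L^j$ occurs.
 If instead there is $y \in \Lambda$ with $\psi (y) = r$, then by symmetry one of the events $\hat D_L^j$ occurs.
 In either case, $D$ occurs.
 Applying Harris' inequality to two decreasing events and using \eqref{eq:slab-positive}, we conclude that
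 $$ \theta \ \geq \ P \,\big(\{0 \notin B (S_{[-R, R]}) \} \cap D^c \big) \ \geq \ P \,(0 \notin B (S_{[-R, R]})) / 2 \ > \ 0. $$
 This completes the proof.
\end{proof}

\section{Proof of Theorems \ref{th:discrete} and \ref{th:static}}
\label{sec:discrete}

Fix $(a, b)$ such that $\theta (a, b) = 0$.
Then $b < 1$, and we only consider nearby parameters with the same property.
We identify $x \in \Z^n$ with the space-time point
$$ (- x_1 w_1 - \cdots - x_n w_n, \ x_1 + \cdots + x_n) \ \in \ \Z^d \times \Z $$
and write $\omega_x$ for its mark.
This map is injective, and the parents of $x$ are now the points $x - e_i$.
We call $x_1 + \cdots + x_n$ the level of $x$, and let $\one := (1, \ldots, 1)$.
In Theorem \ref{th:discrete}, the marks are independent.
In Theorem \ref{th:static}, they are constant on each line $x + \Z \one$, and different lines are independent.
In both cases, their law is invariant under translations and permutations of the coordinates and, since $\psi (\one) = 0$, different layers are independent.

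Let $B (\Lambda)$ be the smallest subset of $\Lambda$ that contains each $x \in \Lambda$ having at least $\omega_x$ parents in this subset.
By \eqref{eq:rule}, the process started from the all occupied configuration at time $-t$ has vacant set $B (\Lambda)$, where $\Lambda$ is the set of points with level larger than $-t$.
Hence, $\theta = P \,(0 \notin B (\Z^n))$.
From now on, vacant means in $B (\Z^n)$.

For $j = 1, \ldots, n$, we write $y \to_j x$ in $\Lambda$ if there are points $z^k \in B (\Lambda)$, for $y_j < k \leq x_j$, such that
\begin{equation}
\label{eq:ladder}
 z^k_j = k \qquad \hbox{and} \qquad y_i \ \leq \ z_i^{y_j + 1} \ \leq \ \cdots \ \leq \ z_i^{x_j} \ \leq \ x_i \quad \hbox{for all} \ i \neq j.
\end{equation}
When $x_j \leq y_j$, the only requirement is that $y_i \leq x_i$ for all $i \neq j$.
In words, one is free to decrease coordinate $j$ and to increase the other coordinates, but each increase of coordinate $j$ must land on a vacant point.
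These are connection rules.

\begin{lemma}
\label{lem:discrete-gain}
 There is $\rho \in (0, 1)$ such that $u^j := \rho \one + (1 - \rho) \,e_j$ is attainable for $\to_j$, for every $j$.
\end{lemma}

\begin{proof}
 We check (H1)--(H5) for the rules with $j \neq 2$ and the forms
 $$ \nu_j (z) \ := \ n z_j - (z_1 + \cdots + z_n). $$

 (H1) For $j \geq 3$, take $Z = e_1$.
 For $j = 1$, take $Z = e_1 + \xi e_3$, where $\xi := \min \{k \geq 0 : \omega_{- k e_3} = 0 \}$ is geometric and is determined by the layer of the origin.

 (H2) For $j \geq 3$, the connection always holds on the cone where $z_j < 0$ and $z_i > 0$ for $i \neq j$.
 For $j = 1$, take the cone where $0 < z_i < (1 - b) \,z_3 / 2$ for all $i \neq 3$.
 Starting from $-z$, repeat $z_1$ times the following move: take one step $e_1$, and then take steps $e_3$ as long as the current mark is not 0.
 Successive moves explore different layers, so the total number of steps $e_3$ is a sum of $z_1$ independent geometric variables with mean $b / (1 - b)$.
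 Uniformly, it is at most $z_3 = |z|$ with probability at least $1 - C e^{- c |z|}$.

 (H3) Since $2 \nu_1 + \nu_3 + \cdots + \nu_n = n \psi$, we can take $c_0 = 1/2$.

 (H4) Let $\Lambda$ be minimal and $y \in \Lambda$.
 The finite set $B (\Lambda) \setminus B (\Lambda \setminus \{y \})$ contains the origin, and each of its points other than $y$ has a parent in this set.
 Following parents, we find a path in $B (\Lambda)$ from $y$ to the origin with steps in $\{e_1, \ldots, e_n \}$.
 Taking for $z^k$ the first point of this path whose coordinate $j$ equals $k$ shows that $y - e_1 \to_j 0$ in $\Lambda$.

 (H5) We have $\nu_3 (e_3) > 0$, and $0 \in B (S)$ implies that $- e_3 \to_3 0$ in $S$.

 By Lemma \ref{lem:key}, some rule $\to_j$ has an attainable vector $u$ with $\nu_j (u) > 0$.
 The attainable cone is convex and invariant under the permutations that fix $j$, so after averaging, we may assume that the coordinates $u_i$ with $i \neq j$ are all equal.
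 They are positive by \eqref{eq:ladder} and because the cone is open, and they are smaller than $u_j$ because $\nu_j (u) > 0$.
 Dividing by $u_j$ gives the result for this value of $j$, and the other values follow by symmetry.
\end{proof}

The next lemma uses these $n$ directions to build an expanding vacant region.

\begin{lemma}
\label{lem:discrete-extinction}
 We have $\theta = 0$ for all parameters close enough to $(a, b)$.
\end{lemma}

\begin{proof}
 Fix parameters for which the estimates defining the attainability of $u^1, \ldots, u^n$ hold, and let $x^{j, r}$ be obtained by rounding down the coordinates of $r^2 u^j$.
 The probability that $x^{j, r} \to_j x^{j, r + 1}$ fails is exponentially small in $r$.
 Therefore, for $r_0$ large, the increasing event
 $$ H \ := \ \{x^{j, r} \to_j x^{j, r + 1} \ \hbox{for all} \ j \ \hbox{and all} \ r \geq r_0 \} $$
 has positive probability.
 On this event, for each $j$ and each $k > r_0^2$, there is a vacant point $z^{j, k}$ whose coordinate $j$ equals $k$ and whose other coordinates $g_{ji} (k)$, $i \neq j$, are nondecreasing in $k$ and satisfy
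\begin{equation}
\label{eq:g}
 |g_{ji} (k) - \rho k| \ \leq \ 4 \sqrt k.
\end{equation}
 Define
 $$ K \ := \ \{x \in \Z^n : x_i > r_0^2 \ \hbox{for all} \ i, \ \hbox{and} \ x_i \geq g_{ji} (x_j) \ \hbox{for all} \ i \neq j \}. $$
 We claim that there is a deterministic $t_0$ such that each $x \in K$ with level $t > t_0$ either has two parents in $K$ or is one of the points $z^{j, k}$.

 The largest coordinate of $x$ is at least $t / n$ so, by \eqref{eq:g}, all its coordinates are at least $\rho t / (2n)$ when $t$ is large.
 Say that $j$ blocks $i$ if $j \neq i$ and $x_i = g_{ji} (x_j)$.
 Since the functions $g$ are nondecreasing, $x - e_i \in K$ whenever $i$ is not blocked.
 Moreover, an index that blocks another one is not itself blocked.
 Indeed, if $j$ blocks $i$ and $i$ blocks $l$, then \eqref{eq:g} gives
 $$ x_l \ = \ g_{il} (g_{ji} (x_j)) \ = \ \rho^2 x_j + O (\sqrt{x_j}), $$
 whereas $x_l \geq \rho x_j - 4 \sqrt{x_j}$, trivially if $l = j$ and by definition of $K$ otherwise.
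 Since $\rho^2 < \rho$, this is impossible for $t$ large.
 Now, assume that $x$ has at most one parent in $K$, so that at most one index is not blocked.
 Then some index $j$ blocks another one, and $j$ must be the only index that is not blocked.
 No other index can be a blocker, so $j$ blocks every $i \neq j$.
 This means that $x = z^{j, x_j}$, which proves the claim.

 Let $H'$ be the increasing event that the finitely many points with nonnegative coordinates and level $t_0$ all have mark 0.
 By Harris' inequality, $P \,(H \cap H') > 0$.
 Since a point with two vacant parents is vacant, the claim and an induction show that, on $H \cap H'$, all the points of $K$ with level at least $t_0$ are vacant.
 By \eqref{eq:g}, for each $R$, these points include the cube $k \one + [-R, R]^n$ for some deterministic $k$.
 Using translation invariance and letting $R \to \infty$, we get
 $$ P \,(B (\Z^n) = \Z^n) \ \geq \ P \,(H \cap H') \ > \ 0. $$
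 The translation by $e_1$ is ergodic because the layers are independent, so this probability is one.
\end{proof}

Lemma \ref{lem:discrete-extinction} shows that the extinction region is open, which proves Theorems \ref{th:discrete} and \ref{th:static}.

\section{Proof of Theorem \ref{th:continuous}}
\label{sec:continuous}

Fix $(\lambda, \kappa)$ with $\lambda < 1 + \kappa$ and $\theta (\lambda, \kappa) = 0$, and an integer $M \geq 2$ such that
\begin{equation}
\label{eq:M}
 \lambda \ < \ (1 - 1/M)(1 + \kappa).
\end{equation}
The process is constructed from three independent Poisson processes on $\R$ at each site.
At a \emph{birth symbol} (rate $\lambda$), the site becomes occupied if both its parents are occupied.
At a \emph{death symbol} (rate one), it becomes vacant.
At an \emph{isolation symbol} (rate $\kappa$), it becomes vacant if both its parents are vacant.
Paths are right-continuous.

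Let $h > 0$, to be chosen later.
We identify $z \in \Z^3$ with the space-time point $((z_1, z_2), z_3 h)$, and let $\omega_z$ be the collection of symbols in the cell
$$ \{(z_1, z_2) \} \times ((z_3 - 1) h, z_3 h]. $$
For $\Lambda \subset \Z^3$ finite, $B (\Lambda) \subset \Z^2 \times \R$ is the vacant set of the process in which all the space-time points outside the cells of $\Lambda$ are forced to be occupied.
For $\Lambda$ infinite, we take the union over finite subsets.
The state at a given point of the process started at a finite time is determined by finitely many cells, so $B := B (\Z^3)$ is almost surely the vacant set of the upper stationary process.
It does not depend on $h$, and vacant now means in $B$.
An event is increasing if it is preserved by adding death or isolation symbols and by removing birth symbols.

We use two connection rules, one for the front and one for the back of a vacant region.
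Inequalities between sites are coordinatewise.
\begin{itemize}
 \item {\bf Front}: $(y, r) \to_1 (x, t)$ in $\Lambda$ if $r \leq t$ and there are a path $y = x^0, \ldots, x^k = x$ with steps in $\{e_1, e_2 \}$ and times $r \leq t_1 \leq \cdots \leq t_k \leq t$ such that $(x^i, t_i) \in B (\Lambda)$ for $1 \leq i \leq k$.
 \item {\bf Back}: $(y, r) \to_3 (x, t)$ in $\Lambda$ if $y \leq x$ and there is a nondecreasing function $p : (r, t] \to \Z^2$, with $y \leq p \leq x$, whose graph lies in the cells of $\Lambda$ and only meets birth symbols at points of $B (\Lambda)$.
  When $t \leq r$, the only requirement is $y \leq x$.
\end{itemize}
We call $u \in \R^2$ a \emph{front velocity} if there is $\delta > 0$ such that, uniformly,
$$ P \,((0, 0) \to_1 (x, t)) \ \geq \ 1 - C e^{- ct} \quad \hbox{for all} \ t > 0 \ \hbox{and} \ x \in \Z^2 \ \hbox{with} \ |x - tu| \leq \delta t, $$
and define \emph{back velocities} in the same way from $\to_3$.
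Both sets of velocities are open, convex, symmetric with respect to the diagonal, contained in the open positive quadrant, and independent of $h$.
If $z \in \R^3$ is attainable and $z_3 > 0$, then $(z_1, z_2) / (z_3 h)$ is a velocity for the same rule.
To see this, round $t$ to a multiple of $h$, downward for the front and upward for the back.

We also need the following classical estimate.
Given independent Poisson processes with rate $\mu$ at the sites of $\Z^2$, a site $y$ and a time $r$, let $T (y) := r$ and, for the other sites $x \geq y$, let $T (x)$ be the first arrival at $x$ after the maximum of $T$ over the parents of $x$ that are $\geq y$.
Then $\mu \,(T - r)$ has the law of the last passage times for independent exponential weights with mean one.
For all $\delta > 0$, there are constants depending only on $\delta$ such that
\begin{equation}
\label{eq:lpp}
 P \,\big(|\mu \,(T (y + z) - r) - (\sqrt{z_1} + \sqrt{z_2})^2| > \delta N \big) \ \leq \ C e^{- cN} \quad \hbox{for all} \ 0 \leq z_1, z_2 \leq N.
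\end{equation}
This is Rost's shape theorem \cite{R} with the large deviation bounds of \cite{J, S}.
Uniformity in $z$ follows from the monotonicity of $T$ by comparison with finitely many directions.

To begin with, we bound the speed of the back,
$$ v \ := \ \inf \,\{m : (m, m) \ \hbox{is a back velocity} \}. $$
Define $T$ from the birth symbols with $(y, r) = (0, 0)$.
Following maximizing parents from $x$ gives a path $0 = x^0, \ldots, x^k = x$, and the function equal to $x^i$ on $[T (x^{i - 1}), T (x^i))$ almost surely meets no birth symbol.
Hence, $(0, 0) \to_3 (x, t)$ whenever $t < T (x)$, and \eqref{eq:lpp} gives
\begin{equation}
\label{eq:v}
 0 \ \leq \ v \ \leq \ \lambda / 4.
\end{equation}

\begin{lemma}
\label{lem:continuous-gain}
 There is a front velocity $(\alpha, \beta)$ such that $\alpha > \beta > 0$ and
 $$ \alpha + \beta + (\alpha - \beta) / M \ > \ 2v. $$
\end{lemma}

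\begin{proof}
 We first check (H1)--(H5), for any $h$, with the linear forms
 $$ \nu_3 (z) \ := \ 2 z_3 - z_1 - z_2 \qquad \hbox{and} \qquad \nu_1 (z) \ := \ \psi (z) - M \nu_3 (z). $$

 (H1) For the back, take $Z = e_1$.
 For the front, take $Z = e_1 + (\xi + 1) \,e_3$, where $\xi$ is the smallest $k \geq 0$ such that the cell $- k e_3$ contains a death symbol.

 (H2) For the back, the connection always holds on the cone where $z_1, z_2 > 0 > z_3$.
 For the front, take the cone where $z_1, z_2 > 0$ and $z_1 + z_2 < \min (h, 1) \,z_3 / 2$.
 Follow a fixed path, waiting before each step for a death symbol at the next site.
 This takes a sum of $z_1 + z_2$ independent exponential times with mean one, which is less than $z_3 h$ with probability at least $1 - C e^{- c |z|}$.

 (H3) This follows from $\nu_1 + M \nu_3 = \psi$.

 (H4) Let $\Lambda$ be minimal and $y \in \Lambda$, and call the points of $B (\Lambda) \setminus B (\Lambda \setminus \{y \})$ discrepancies.
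 The origin is a discrepancy.
 Outside the cell $y$, a discrepancy can only be created at a birth or isolation symbol at which one of the parents is a discrepancy.
 The cells of $\Lambda$ contain finitely many symbols so, tracing discrepancies backward, we find a path in $B (\Lambda)$ from a point of the cell $y$ to the origin that moves forward in time and jumps from parents to children.
 This path shows that $y - e_1 \to_3 0$ and $y - e_1 - e_3 \to_1 0$ in $\Lambda$.

 (H5) We have $\nu_3 (e_3) > 0$.
 If $0 \in B (S)$ almost surely then, by invariance under time translations, almost surely $(0, t) \in B (S)$ for all rational $t$.
 A site can only become vacant at one of its symbols, so this extends to all $t$, and $- e_3 \to_3 0$ in $S$.

 By (H2), front velocities exist.
 By symmetry and openness, it suffices to find one that satisfies the displayed inequality, without the condition $\alpha > \beta$.
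 If $v = 0$, any of them does.
 Otherwise, take $h := 1/v$ and apply Lemma \ref{lem:key}.
 A vector $z$ attainable for the back with $\nu_3 (z) > 0$ would satisfy $2 z_3 > z_1 + z_2 > 0$, and give a back velocity whose coordinates sum to less than $2v$.
 By symmetry and convexity, this contradicts the definition of $v$.
 Therefore, there is a vector $z$ attainable for the front with $\nu_1 (z) > 0$.
 Its coordinates are positive, and $(\alpha, \beta) := v \,(z_1, z_2) / z_3$ satisfies the inequality.
\end{proof}

By \eqref{eq:M}, \eqref{eq:v} and Lemma \ref{lem:continuous-gain}, there are a back velocity $(m, m)$ and constants $m', V', V$ such that
\begin{equation}
\label{eq:speeds}
 2m \ < \ 2m' \ < \ V' \ < \ V \ < \ \min \big\{\alpha + \beta + (\alpha - \beta) / M, \ (1 - 1/M)(1 + \kappa) / 2 \big\}.
\end{equation}
From now on, we work with any parameters so close to the fixed ones that \eqref{eq:speeds} and the estimates defining the velocities $(m, m)$, $(\alpha, \beta)$ and $(\beta, \alpha)$ still hold. Let
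$$ s (x) := x_1 + x_2, \qquad \ell (x) := s (x) + |\psi (x)| / M, \qquad q := (\alpha - \beta) / (\alpha + \beta) \in (0, 1), $$
and, for $N > 0$, define the kite
$$ K_N \ := \ \{x \in \Z^2 : |\psi (x)| \leq q \,s (x) \ \hbox{and} \ \ell (x) \leq N \}. $$
Fix $\ep > 0$ such that $m' \ep < (1 - q) / 4$ and $V \ep < 1$, and let
$$ k \ := \ \lceil m' \ep N \rceil \qquad \hbox{and} \qquad N' \ := \ N + V' \ep N - 2k. $$
The next lemma shows that a large vacant kite produces a larger one.

\begin{lemma}
\label{lem:kite}
 For all $N$ large, there is an increasing event $G_N$ with probability at least $1 - C e^{- c \sqrt N}$ on which the following holds almost surely:
 if $K_N$ is vacant at time zero, then $(k, k) + K_{N'}$ is vacant at time $\ep N$.
\end{lemma}

\begin{proof}
 The event $G_N$ is the intersection of the three increasing events required below, and we assume that $K_N$ is vacant at time zero. \medskip

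\noindent {\bf The back} -- Let $\delta := (m' - m) \,\ep / 2$.
 At the times $t_i := i \sqrt N$, take the sites $\lfloor \delta N + m t_i \rfloor \,(1, 1)$, and require that consecutive points are connected by the back rule until time $\ep N$ is passed.
 Since $(m, m)$ is a back velocity, this fails with probability at most $C e^{- c \sqrt N}$.
 It gives a nondecreasing function $p$ on $(0, \ep N]$ that only meets birth symbols at vacant points and satisfies
 $$ p (t) \ = \ (\delta N + mt)(1, 1) + O (\sqrt N). $$
 In particular, $p (t) \in K_N$ and $p (t) \leq (k, k)$ for $N$ large.

 Each $x \in K_N$ with $x \geq p (t)$ and $x \neq p (t)$ has a parent in $K_N$ that is $\geq p (t)$.
 If $x$ and $p (t)$ have a coordinate in common, this follows from convexity.
 Otherwise, both parents are $\geq p (t)$, and a parent with the smallest value of $|\psi|$ belongs to $K_N$; when $\psi (x) = 0$, we use here that $s (x) \geq \delta N$.
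 Now, suppose that there is a first time $t \in (0, \ep N]$ at which a site $x \in K_N$ with $x \geq p (t)$ becomes occupied.
 We cannot have $x = p (t)$, by the property of $p$.
 But if $x \neq p (t)$ then, since $p$ is nondecreasing, the parent found above is still vacant, which prevents the birth.
 It follows that
\begin{equation}
\label{eq:back}
 \hbox{each $x \in K_N$ with $x \geq (k, k)$ is vacant throughout $[0, \ep N]$}.
\end{equation}

\noindent {\bf The two tips} -- Let $s_0 := \lfloor N / (1 + q/M) \rfloor$, and let $y^+$ and $y^-$ be the sites of $K_N \cap \{s = s_0 \}$ with the largest and smallest values of $\psi$.
 Require that the sites $y^+ + \lfloor t_i \,(\alpha, \beta) \rfloor$ at times $t_i$ are consecutively connected by the front rule until $s$ exceeds $2N$, and similarly for $y^-$ and $(\beta, \alpha)$.
 This again fails with probability at most $C e^{- c \sqrt N}$.
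 It gives a path $\Gamma^+$ starting from $y^+$, with steps in $\{e_1, e_2 \}$, and times $\sigma (x)$, nondecreasing along the path from $\sigma (y^+) = 0$, such that
\begin{equation}
\label{eq:tip}
 (x, \sigma (x)) \in B \qquad \hbox{and} \qquad x \ = \ y^+ + \sigma (x)(\alpha, \beta) + O (\sqrt N) \qquad \hbox{for all} \ x \in \Gamma^+,
\end{equation}
 and a similar path $\Gamma^-$.
 On these paths, $\psi = \pm q s + O (\sqrt N)$.

 Let $\mathcal R$ be the set of sites with $s_0 \leq s \leq 2N$ that lie on or between the two paths.
 Their coordinates are at least $(1 - q) s_0 / 2 \geq k$.
 A site of $\mathcal R$ is called a source if it belongs to $\Gamma^+ \cup \Gamma^- \cup K_N$, and an inner site otherwise.
 Both parents of an inner site are in $\mathcal R$.
 Set $\sigma := 0$ at the sources that are not on the paths.
 For an inner site $x$, let $\sigma (x)$ be the time of the first death or isolation symbol at $x$ after the maximum of $\sigma$ over its parents.
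 Then,
\begin{equation}
\label{eq:stay}
 \hbox{each $x \in \mathcal R$ is vacant at all times $t$ such that $\sigma (x) \leq t \leq \ep N$}.
\end{equation}
 For the sites of $K_N$, this is \eqref{eq:back}.
 For the other sites, it follows by induction on $s (x)$: if $\sigma (x) \leq \ep N$, then $x$ is vacant at time $\sigma (x)$ and has a parent that remains vacant from that time until time $\ep N$. \medskip

\noindent {\bf The front} -- Let $\delta' := \ep \,(1 - V' / V) / 2$ and $r_y := (\ell (y) - N) / V + \delta' N$.
 Let $T_y$ be the passage times defined from the death and isolation symbols, starting from $y$ at the deterministic time $r_y$.
 Require that
 $$ T_y (x) \ \leq \ r_y + \frac{2 \,(s (x) - s (y))}{1 + \kappa} + \delta' N \qquad \hbox{for all sites} \ y \leq x \ \hbox{in} \ [0, 2N]^2. $$
 Since $(\sqrt{z_1} + \sqrt{z_2})^2 \leq 2 (z_1 + z_2)$, this fails with probability at most $C e^{- cN}$ by \eqref{eq:lpp}.

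 If $y$ is on one of the two paths, then \eqref{eq:speeds} and \eqref{eq:tip} give $\ell (y) \geq N + V \sigma (y) - O (\sqrt N)$, so $\sigma (y) \leq r_y$.
 The same inequality holds for any other source $y$ that is a parent of an inner site.
 Indeed, an inner site satisfies either $\ell > N$ or $|\psi| > q s \geq q s_0$, hence $\ell \geq N - 2$, so that $\ell (y) \geq N - 4$ and $r_y \geq 0$.

 Starting from an inner site $x$ and following parents that maximize $\sigma$ until reaching a source $y$, we therefore get $\sigma (x) \leq T_y (x)$.
 In addition, by \eqref{eq:speeds},
 $$ \frac{2 \,(s (x) - s (y))}{1 + \kappa} \ \leq \ \frac{(1 - 1/M)(s (x) - s (y))}{V} \ \leq \ \frac{\ell (x) - \ell (y)}{V}. $$
 Combining these bounds, for all $x \in \mathcal R$,
\begin{equation}
\label{eq:sigma}
 \sigma (x) \ \leq \ \max \,\{0, \ (\ell (x) - N) / V + 2 \delta' N \}.
\end{equation}

 To conclude, let $x \in (k, k) + K_{N'}$, so that
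 $$ x \geq (k, k), \qquad |\psi (x)| \leq q \,(s (x) - 2k), \qquad \ell (x) \leq N + V' \ep N \leq 2N. $$
 If $s (x) \leq s_0$, then $x \in K_N$, so $x$ is vacant at time $\ep N$ by \eqref{eq:back}.
 Otherwise, $x \in \mathcal R$ for $N$ large and \eqref{eq:sigma} gives $\sigma (x) \leq \ep N$, so $x$ is vacant at time $\ep N$ by \eqref{eq:stay}.
\end{proof}

\begin{lemma}
\label{lem:continuous-extinction}
 We have $\theta = 0$ for all parameters close enough to the fixed ones.
\end{lemma}

\begin{proof}
 Since $V' > 2m'$, there is $\ep' > 0$ such that $N' \geq (1 + \ep') N$ for all $N$ large.
 Starting from $N_0$, let $N_{i + 1} := N_i'$, and translate each event $G_{N_i}$ to the deterministic position and time of the kite produced by the previous step.
 For $N_0$ large, Lemma \ref{lem:kite} shows that the intersection of these increasing events has positive probability.
 The increasing event that $K_{N_0}$ is vacant at time zero also has positive probability so, by Harris' inequality, all these events occur together with positive probability.
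 In this case, all the successive kites are vacant, and they contain arbitrarily large squares.
 By invariance under space and time translations, $\Z^2$ is entirely vacant at time zero with positive probability.
 By ergodicity of the spatial translations, this probability is one.
\end{proof}

Lemma \ref{lem:continuous-extinction} shows that the extinction region is open in $\{\lambda < 1 + \kappa \}$, which proves Theorem \ref{th:continuous}.

\end{document}
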